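\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}

\title[Central twistings and perfect groups]{Central Twistings and the Integral Isomorphism Problem for Perfect Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}Abstract\end{center}

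We show that a finite perfect group need not be determined by its integral group ring, even if its Schur multiplier is trivial. The two groups in our example differ by a central twisting, which is the cup product of two classes of degree one. This twisting becomes trivial in the centre of a group ring once either $2$ or $7$ is inverted. The obstruction to combining the two trivializations is a class in the $K$-theory of the group ring, and it disappears after induction to a large simple group. Earlier published counterexamples, which go back to Hertweck, have non-trivial abelianization.

\section{Introduction}

The isomorphism problem for integral group rings, which originates in Higman's thesis \cite{Hig}, asks whether $\Z G\cong \Z H$ implies $G\cong H$ for finite groups $G$ and $H$. The answer is positive for metabelian groups by Whitcomb \cite{Wh} and for nilpotent groups by Roggenkamp and Scott \cite{RS}. It is negative in general: Hertweck \cite{Her} found two solvable groups of order $2^{21}97^{28}$ which are not isomorphic and have the same integral group ring.

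For perfect groups the known evidence points the other way. Kimmerle, Lyons, Sandling and Teague \cite{KLST} proved that $\Z G$ determines the chief factors of $G$, so the answer is positive for simple groups and for their direct products. Hertweck's groups can be enlarged by direct and wreath products, but these operations keep a non-trivial abelian quotient. Passing to the derived subgroup or to a covering group does not help directly, because an isomorphism of group rings has no reason to follow along. As far as we know the perfect case has remained open. The purpose of this paper is to settle it. We do so within the narrower class of \emph{superperfect} groups, those with $H_1(G;\Z)=H_2(G;\Z)=0$.

Let us describe the construction. Suppose that a finite group $C$ acts on a finite group $N$. A $2$-cocycle $\delta$ on $C$ with values in the centre $Z(N)$ deforms the semidirect product $N\rtimes C$ into another extension $N\rtimes_\delta C$. The group $Z(N)$ lies in the much larger group of central units of a group ring $RN$. If $\delta$ is in the kernel of
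\begin{equation}\label{intromap}
H^2(C;Z(N))\longrightarrow H^2(C;Z(RN)^\times),
\end{equation}
then the two extensions have isomorphic group rings over $R$. Our twisting is obtained from the product
\begin{equation}
H^1(C;Z(N))\times H^1(C;\F_7)\longrightarrow H^2(C;Z(N)).
\end{equation}
A product vanishes as soon as one of its factors does. We arrange that the first factor becomes a coboundary when $7$ is inverted. When $2$ is inverted the group ring splits into two summands, and on each of them one of the two factors becomes a coboundary. This gives isomorphisms over $\Z[1/7]$ and over $\Z[1/2]$. To reach $\Z$ we induce the whole situation from $C$ to a larger group $L$.

Our main result is the following.

\begin{theorem}\label{mainintro}
There exist finite superperfect groups $G$ and $H$ such that
\[
\Z G\cong \Z H\qquad\text{and}\qquad G\not\cong H .
\]
For every sufficiently large $n$ they can be chosen as extensions of the simple group $\SL_n(2)$ by one and the same superperfect group.
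\end{theorem}

The proof rests on four statements:
\begin{enumerate}
\item The product twisting $\delta$ is not a coboundary, proposition \ref{nontrivial}.
\item It takes values in the centre of a superperfect group $N$, proposition \ref{Nsuperperfect}.
\item It has trivializations over $\Z[1/7]$ and $\Z[1/2]$ which are compatible over $\Q$, proposition \ref{localtrivial}.
\item Compatible trivializations give an isomorphism over $\Z$ after induction, theorem \ref{globalization}.
\end{enumerate}

Several of the underlying ideas are classical. Dade \cite{Dade} played two primes against each other to obtain distinct groups with the same group algebra over every field. Mazur \cite{Maz} changed an extension by means of units in the group ring of its kernel. Roggenkamp and Zimmermann \cite{RZ} constructed such units locally and then dealt with a class group obstruction, and the ideas of \cite{Maz,RZ} are the starting point of \cite{Her}. We do not use Hertweck's groups. Working with central cocycles has the advantage that the kernel $N$ can be chosen with vanishing homology in degrees one and two, and that both trivializations are given by short formulas.

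In the last section we obtain arbitrarily large families of superperfect groups with one integral group ring, and we comment on the twisted group rings of these groups.

\section{Preliminaries on twistings}

All groups are finite, apart from groups of units, and act on the left. We write $Z(\cdot)$ for the centre of a group or of a ring.

\subsection{Twisted extensions}
Let $C$ act on $N$ by automorphisms.

\begin{definition}
A \emph{twisting} is a normalized $2$-cocycle $\delta:C\times C\to Z(N)$. The \emph{twisted extension} $N\rtimes_\delta C$ is the set $N\times C$ with the product
\[
(n,g)(m,h)=\bigl(n\,g(m)\,\delta(g,h),\,gh\bigr).
\]
\end{definition}

Since $\delta$ is central, conjugation by $(n,g)$ on $N$ is $m\mapsto n\,g(m)\,n^{-1}$, exactly as in $N\rtimes C$.

\begin{example}\label{examples}
\begin{enumerate}
\item If $N$ is abelian, then $N\rtimes_\delta C$ splits over $N$ if and only if $\delta$ is a coboundary.
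\item (Product twisting) Let $O\subset Z(N)$ be a $C$-invariant subgroup of prime exponent $r$. Let $\alpha:C\to O$ be a $1$-cocycle and $w:C\to\F_r$ a homomorphism. Their cup product $\delta(g,h)=\alpha(g)^{w(h)}$ is a twisting.
\end{enumerate}
\end{example}

\subsection{Trivializations}

\begin{definition}
Let $R$ be a commutative ring. A \emph{trivialization} of $\delta$ over $R$ is a map $u:C\to Z(RN)^\times$ such that
\[
\delta(g,h)=u(g)\,g(u(h))\,u(gh)^{-1}\qquad (g,h\in C).
\]
\end{definition}

\begin{lemma}\label{ju}
A trivialization $u$ over $R$ defines an isomorphism of $R$-algebras
\[
j_u:R[N\rtimes_\delta C]\longrightarrow R[N\rtimes C],\qquad j_u(n,g)=n\,u(g)\,g .
\]
\end{lemma}

\begin{proof}
We have $u(1)=1$ and
\[
n\,u(g)\,g\cdot m\,u(h)\,h=n\,g(m)\,u(g)\,g(u(h))\,gh=n\,g(m)\,\delta(g,h)\,u(gh)\,gh ,
\]
so $j_u$ is a unital homomorphism. For each $g$ it maps $RN\cdot(1,g)$ bijectively onto $RN\cdot g$.
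\end{proof}

\begin{definition}\label{deflocal}
The twisting $\delta$ is \emph{locally trivial} if there are distinct primes $r$ and $q$, a trivialization $u$ over $\Z[1/r]$, a trivialization $v$ over $\Z[1/q]$ and an element $z\in Z(\Q N)^\times$ such that
\begin{equation}\label{compatible}
v(g)=z\,u(g)\,g(z)^{-1}\qquad(g\in C).
\end{equation}
\end{definition}

In this situation $j_v(x)=z\,j_u(x)\,z^{-1}$ for all $x\in\Q[N\rtimes_\delta C]$, because $z$ commutes with $\Q N$ and $g(z)^{-1}g=g\,z^{-1}$. The existence of $z$ can be tested on characters, by the usual argument for Hilbert's Theorem 90.

\begin{lemma}\label{H90}
Let $u$ and $v$ be trivializations of $\delta$ over $\Q$. Suppose that $\chi(u(g))=\chi(v(g))$ whenever $g\in C$ and $\chi:Z(\Q N)\to\C$ is a unital ring homomorphism with $\chi\circ g=\chi$. Then \eqref{compatible} holds for some $z\in Z(\Q N)^\times$.
\end{lemma}

\begin{proof}
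The quotient $\gamma=v/u$ satisfies $\gamma(gh)=\gamma(g)\,g(\gamma(h))$. For $y\in Z(\Q N)$ put $z_y=\sum_{h\in C}\gamma(h)\,h(y)$. Then $\gamma(g)\,g(z_y)=z_y$, so it is enough to find $y$ with $z_y$ invertible.

Fix $\chi$. The map $y\mapsto\chi(z_y)$ is a linear combination of the ring homomorphisms $\chi\circ h$. By hypothesis the total coefficient of $\chi$ itself is the order of the stabilizer of $\chi$ in $C$. Distinct ring homomorphisms to $\C$ are linearly independent, so this map is not zero. There are finitely many $\chi$, and a $\Q$-vector space is not a finite union of proper subspaces. Hence for some $y$ we have $\chi(z_y)\neq0$ for all $\chi$. Since $Z(\Q N)$ is a product of number fields, this $z_y$ is a unit.
\end{proof}

\subsection{The locally free class group}\label{classgroup}
We recall three facts, for which we refer to \cite{Fr}, \cite{Jac} and \cite[\S49, \S51]{CR}. Let $G$ be a group, $r$ a prime and $y\in(\Q_rG)^\times$. Denote by $J(y)$ the left $\Z G$-lattice in $\Q G$ whose completion is $\Z_rG\,y$ at $r$ and $\Z_pG$ at every other prime $p$. It is locally free of rank one.
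\begin{itemize}
\item[(K1)] The locally free class group $\Cl(\Z G)\subset K_0(\Z G)$ is a finite abelian group.
\item[(K2)] The map $c_G:(\Q_rG)^\times\to\Cl(\Z G)$, $c_G(y)=[J(y)]-[\Z G]$, is a group homomorphism. If $K\subset G$ and $y\in(\Q_rK)^\times$, then $c_G(y)$ is the image of $c_K(y)$ under the induction homomorphism $\Cl(\Z K)\to\Cl(\Z G)$.
\item[(K3)] (Jacobinski) Suppose that $G$ satisfies the \emph{Eichler condition}: no simple component of $\Q G$ is a totally definite quaternion algebra. If $c_G(y)=0$, then $J(y)$ is free.
\end{itemize}

\section{A product twisting}\label{sectiontwisting}

In this section modules are written additively. Let $S=\SL_7(8)$, and fix once and for all an integer $k$ such that
\begin{equation}\label{choicek}
7^k\nmid 7\,|S| .
\end{equation}
In particular $k\geq2$. Let $P=\{b_s: s\in\F_{49}\}$ be a copy of the additive group of $\F_{49}$, and let $c$ generate a cyclic group of order $7^k$. We put
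\[
C=\langle c\rangle\times P,\qquad w:C\to\F_7,\quad w(c^ib_s)=i \bmod 7 .
\]

\subsection{The module and the function $f$}
Let $P$ act on $X_1=\F_{49}^{\,2}$ by $b_s(x,y)=(x+sy,y)$. Choose a finite free $\F_7P$-module $X_2$ and an injective $P$-map $\iota:X_1\to X_2$; for instance $X_2$ can be the module of all maps $P\to X_1$. We make $X=X_1\oplus X_2$ into an $\F_7C$-module by letting $P$ act diagonally and setting
\[
c(\xi_1,\xi_2)=(\xi_1,\ \xi_2+\iota\xi_1).
\]
The seventh power of every element of $C$ acts trivially on $X$.

Let $Z$ be the $C$-module of all functions $X\to\F_7$, with $(g\varphi)(\xi)=\varphi(g^{-1}\xi)$. Let $O\subset Z$ be the submodule of linear functions and $A\subset Z$ the submodule of affine functions. Thus $A=O\oplus\F_7a_0$, where $a_0$ is the constant function $1$.

Write $\Tr$ for the trace $\F_{49}\to\F_7$. For $\xi=((x,y),\xi_2)\in X$ we define
\[
f(\xi)=\Tr\bigl((x/y)^7\,y\bigr)\quad\text{if }y\neq0,\qquad f(\xi)=0\quad\text{if }y=0 .
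\]

\begin{lemma}\label{propertiesf}
The function $f\in Z$ has the following properties.
\begin{enumerate}
\item $f(m\xi)=mf(\xi)$ for $m\in\F_7$.
\item For every $g\in C$ the function $\alpha(g)=gf-f$ lies in $O$. Explicitly, $\alpha(c^ib_s)(\xi)=-\Tr(s^7y)$.
\item If $w(g)\neq0$, then $f$ vanishes at every point fixed by $g$, and $f\in(g-1)Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. Let $g=c^ib_s$. Since $(x/y+s)^7=(x/y)^7+s^7$, we have
\begin{equation}\label{fshift}
f(g^j\xi)=f(\xi)+j\Tr(s^7y)\qquad(j\in\Z),
\end{equation}
and this also holds when $y=0$. Taking $j=-1$ gives (2).

Suppose that $7\nmid i$ and $g\xi=\xi$. If $s\neq0$, then $x+sy=x$ gives $y=0$. If $s=0$, then $i\,\iota\xi_1=0$ gives $\xi_1=0$. In both cases $f(\xi)=0$. The other $\langle g\rangle$-orbits have length $7$, and by \eqref{fshift} the sum of $f$ over such an orbit is $7f(\xi)+21\Tr(s^7y)=0$. A function whose sum over every $\langle g\rangle$-orbit is zero lies in $(g-1)Z$.
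\end{proof}

\subsection{The cocycle}
The map $\alpha:C\to O$ is a $1$-cocycle. We define
\begin{equation}\label{defdelta}
\delta(g,h)=w(h)\,\alpha(g)\in O .
\end{equation}

\begin{proposition}\label{nontrivial}
The class of $\delta$ in $H^2(C;A)$ is not zero.
\end{proposition}

\begin{proof}
Since $O$ is a direct summand of $A$, it is enough to work in $O$. Suppose that $\delta(g,h)=t(g)+g\,t(h)-t(gh)$ for a map $t:C\to O$. As $\delta$ vanishes on $P\times P$, the restriction $t|_P$ is a $1$-cocycle. For $b\in P$ we have
\begin{equation}\label{alphat}
\alpha(b)=\delta(b,c)-\delta(c,b)=(b-1)\,t(c)-(c-1)\,t(b).
\end{equation}
As a $P$-module, $O=X_1^*\oplus X_2^*$. The operator $c-1$ commutes with $P$ and kills $X_1^*$. The module $X_2^*$ is free, so the $X_2^*$-component of $t|_P$ is a coboundary. Therefore $b\mapsto(c-1)t(b)$ is a coboundary. By \eqref{alphat} there is $\ell\in O$ with $\alpha(b)=(b-1)\ell$ for all $b\in P$.

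The restriction of $\ell$ to $X_1$ has the form $\ell(x,y)=\Tr(\mu x+\nu y)$. We obtain $\Tr(s^7y)=\Tr(\mu sy)$ for all $s$ and $y$, and hence $s^7=\mu s$ for all $s\in\F_{49}$. A polynomial of degree $7$ cannot have $49$ roots.
\end{proof}

\section{A superperfect kernel}

We now place $O$ in the centre of a superperfect group. From here on $Z$, $A$ and $O$ are written multiplicatively, so that $\delta(g,h)=\alpha(g)^{w(h)}$.

\subsection{The group $N$}
The group $S=\SL_7(8)$ is superperfect \cite{St}. Its centre has order $7$, and we identify it with $\F_7$. Let $M=S^X$ be the group of maps $X\to S$, on which $C$ acts through $X$. Then $M$ is superperfect by the K\"unneth formula, and $Z(M)=Z$. Put
\[
E=M\rtimes C,\qquad E_0=A\rtimes C\subset E .
\]
The elements $a_0$ and $c^7$ are central in $E$, and so is $c_0=c^{7^{k-1}}$.

Let $\F$ be a finite field of characteristic $2$ containing a root of unity $\rho$ of order $7^k$, and let $\varepsilon=\rho^{7^{k-1}}$. Let $D$ be the Heisenberg group over $\F$, that is, $\F^3$ with the product
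\[
(d_1,d_2,d_3)(d_1',d_2',d_3')=(d_1+d_1',\ d_2+d_2',\ d_3+d_3'+d_1d_2').
\]
It is a $2$-group of exponent $4$. For every non-central $d\in D$ we have
\begin{equation}\label{camina}
[d,D]=Z(D)=\{(0,0,d_3): d_3\in\F\}.
\end{equation}
An element $\lambda\in\F^\times$ acts on $D$ by $(d_1,d_2,d_3)\mapsto(\lambda d_1,\lambda d_2,\lambda^2d_3)$. Evaluation at $0\in X$ is $C$-invariant, so
\[
\theta:E_0\to\F^\times,\qquad\theta(a\,c^ib_s)=\varepsilon^{a(0)}\rho^i\quad(a\in A)
\]
is a homomorphism. Consider the induced group
\[
B=\{\phi:E\to D\ :\ \phi(ee_0)=\theta(e_0)^{-1}\phi(e)\text{ for all }e\in E,\ e_0\in E_0\},
\]
on which $E$ acts by left translation. It is a direct product of copies of $D$ indexed by $E/E_0$, and $E$ permutes the factors as it permutes the cosets. Two properties follow at once from the definition.
\begin{itemize}
\item[(B1)] The group $O$ acts trivially on $B$, since it is normal in $E$ and contained in the kernel of $\theta$.
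\item[(B2)] The central elements $a_0$ and $c_0$ act on each factor of $B$ as $\varepsilon$. In particular they fix no element of $B$ other than $1$.
\end{itemize}

\begin{definition}
We put $N=B\rtimes M$, with the action of $C$ by conjugation in $B\rtimes E$.
\end{definition}

By (B1) we have $O\subset Z(N)$, so $\delta$ is a twisting for the action of $C$ on $N$.

\subsection{Homology in low degrees}

\begin{proposition}\label{Nsuperperfect}
The group $N$ is superperfect.
\end{proposition}

\begin{proof}
We first show that $a_0-1$ is invertible on $H_1(B;\Z)$ and on $H_2(B;\Z)$. The groups $V=B/Z(B)=H_1(B;\Z)$ and $Z(B)$ are $\F$-vector spaces on which $a_0$ acts by $\varepsilon$ and by $\varepsilon^2$. Regard them as $\F_2$-vector spaces. The eigenvalues of $a_0$ on them are then among the conjugates $\varepsilon,\varepsilon^2,\varepsilon^4$. No sum of two elements of $\{1,2,4\}$ is divisible by $7$. Hence $1$ is not an eigenvalue of $a_0$ on $V$, on $Z(B)\otimes V$, or on $H_2(V;\Z)=\Lambda^2V$. Ganea's natural exact sequence \cite{Ga} for a central extension,
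\[
Z(B)\otimes V\longrightarrow H_2(B;\Z)\longrightarrow H_2(V;\Z),
\]
now shows that $a_0-1$ is injective, hence invertible, on the finite group $H_2(B;\Z)$.

A central element of $M$ acts as the identity on the homology of $M$ with any coefficients \cite[Chapter III]{Br}. It follows that $H_i(M;H_j(B;\Z))=0$ for $j=1,2$ and all $i$. Since also $H_1(M;\Z)=H_2(M;\Z)=0$, the Lyndon--Hochschild--Serre spectral sequence gives the result.
\end{proof}

\subsection{Central idempotents}
Let $e_B=|B|^{-1}\sum_{b\in B}b$. The next lemma says that the class of $w$ becomes trivial on the complement of $e_B$. It is the reason for the choice \eqref{choicek}.

\begin{lemma}\label{idempotents}
There are pairwise orthogonal central idempotents $e_j$ of $\Z[1/2]N$, indexed by $j\in\F_7$, such that
\[
\sum_{j\in\F_7}e_j=1-e_B,\qquad g(e_j)=e_{j+w(g)}\quad(g\in C).
\]
\end{lemma}

\begin{proof}
Extend $w$ to $E$ by making it trivial on $M$. Let $\mathcal I$ be the set of primitive central idempotents of $\Q B$ other than $e_B$. They belong to $\Z[1/2]B$ and are permuted by $E$. Since $B$ has exponent $4$, each of them corresponds to a set of one or two non-trivial irreducible complex characters.

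We claim that the stabilizer in $E$ of any $e\in\mathcal I$ is contained in the kernel of $w$. Suppose that $g=m\,c^ib_s$ fixes $e$, where $m\in M$ and $7\nmid i$. We have $g^7=m'c^{7i}$ for some $m'\in M$. Since $c^7$ is central and the exponent of $M$ divides $|S|$,
\[
g^{7|S|}=c^{7|S|i}.
\]
This element is not trivial by \eqref{choicek}. Thus $c_0$ is a power of $g$ and fixes $e$. As $c_0$ has order $7$, it fixes a non-trivial irreducible character of $B$. By Brauer's permutation lemma \cite[Theorem 6.32]{Is} it also fixes a non-trivial conjugacy class. The size of that class is a power of $2$, so $c_0$ fixes one of its elements. This contradicts (B2) and proves the claim.

By choosing a representative in each $E$-orbit we get a map $\sigma:\mathcal I\to\F_7$ with $\sigma(ge)=\sigma(e)+w(g)$. Let $e_j$ be the sum of the $e\in\mathcal I$ with $\sigma(e)=j$. It is central in $\Z[1/2]B$ and is fixed by $M$, so it is central in $\Z[1/2]N$. The two formulas are immediate.
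\end{proof}

\section{The two trivializations}

We will use the following identity twice. Let $F$ be an element with $F^7=1$ in a commutative ring on which $C$ acts, and put $u(g)=F^{w(g)}$. Then
\begin{equation}\label{powerformula}
u(g)\,g(u(h))\,u(gh)^{-1}=\bigl(g(F)F^{-1}\bigr)^{w(h)} .
\end{equation}

\subsection{Inverting $7$}
Let $\zeta=e^{2\pi i/7}$. The characters of $O$ are the maps $\psi_\xi(o)=\zeta^{o(\xi)}$ for $\xi\in X$. Define $\widehat f\in\C O$ by
\[
\psi_\xi(\widehat f\,)=\zeta^{f(\xi)}\qquad(\xi\in X).
\]
The coefficient of $o$ in $\widehat f$ is $|O|^{-1}\sum_\xi\zeta^{f(\xi)-o(\xi)}$. By lemma \ref{propertiesf}(1) the sum is Galois invariant, hence an integer. Therefore $\widehat f\in\Z[1/7]O\subset Z(\Z[1/7]N)$. Evaluating on all $\psi_\xi$ we find that $\widehat f^{\,7}=1$ and $g(\widehat f\,)\widehat f^{-1}=\alpha(g)$. By \eqref{powerformula},
\begin{equation}\label{defu}
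u(g)=\widehat f^{\,w(g)}
\end{equation}
is a trivialization of $\delta$ over $\Z[1/7]$.

\subsection{Inverting $2$}
Here we regard $f$ as an element of the group $Z=Z(M)$. It is not central in $N$, but $e_Bf$ is central in $\Z[1/2]N$, because $e_B\,\Z[1/2]N\cong\Z[1/2]M$. Put
\begin{equation}\label{defv}
v(g)=e_B\,f^{\,w(g)}+\sum_{j\in\F_7}e_j\,\alpha(g)^{\,j-w(g)} .
\end{equation}
This is a central element of $\Z[1/2]N$ whose seventh power is $1$.

\begin{lemma}
The map $v$ is a trivialization of $\delta$ over $\Z[1/2]$.
\end{lemma}

\begin{proof}
On the summand of $e_B$ this is \eqref{powerformula}. On the summand of $e_j$, put $m=j-w(g)-w(h)$. By lemma \ref{idempotents} the three elements $v(g)$, $g(v(h))$ and $v(gh)$ have the components
\[
\alpha(g)^{\,m+w(h)},\qquad g(\alpha(h))^{m},\qquad \bigl(\alpha(g)\,g(\alpha(h))\bigr)^{m}.
\]
The product of the first two, divided by the third, is $\alpha(g)^{w(h)}=\delta(g,h)$.
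\end{proof}

\subsection{Compatibility}

\begin{proposition}\label{localtrivial}
The twisting $\delta$ is locally trivial.
\end{proposition}

\begin{proof}
We apply lemma \ref{H90} to \eqref{defu} and \eqref{defv}. Let $\chi:Z(\Q N)\to\C$ be a unital ring homomorphism fixed by $g\in C$. We show that $\chi(u(g))=\chi(v(g))=1$. The restriction of $\chi$ to $O$ is $\psi_\xi$ for a point $\xi$ with $g\xi=\xi$.

First, $\chi(u(g))=\zeta^{w(g)f(\xi)}$. By lemma \ref{propertiesf}(3), either $w(g)=0$ or $f(\xi)=0$. So $\chi(u(g))=1$.

Next, $\chi$ takes the value $1$ on exactly one of the idempotents $e_B$, $e_j$. If $\chi(e_j)=1$, then $\chi(v(g))$ is a power of
\[
\chi(\alpha(g))=\zeta^{f(g^{-1}\xi)-f(\xi)}=1 .
\]
If $\chi(e_B)=1$, then $\varphi\mapsto\chi(e_B\varphi)$ is a $g$-invariant character of the group $Z$, and $\chi(v(g))=\chi(e_Bf)^{w(g)}$. When $w(g)\neq0$, lemma \ref{propertiesf}(3) gives $f=g(\varphi)\varphi^{-1}$ for some $\varphi\in Z$, and so $\chi(e_Bf)=1$. In all cases $\chi(v(g))=1$.
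\end{proof}

\section{Induction and the class group}

In this section $C$ is any group acting on any group $N$, and $\delta$ is any twisting.

\subsection{Induced twistings}\label{induced}
Let $L$ be a group containing $C$, let $\Omega=L/C$, and let $\omega_0$ be the trivial coset. Choose coset representatives $t_\omega$ with $t_{\omega_0}=1$, and put $\kappa(g,\omega)=t_{g\omega}^{-1}\,g\,t_\omega\in C$. Then
\[
\kappa(gh,\omega)=\kappa(g,h\omega)\,\kappa(h,\omega),\qquad \kappa(g,\omega_0)=g\ \text{ for }g\in C .
\]
Let $i_\omega:N\to N^\Omega$ be the inclusion of the factor with index $\omega$. We use the same symbol for the induced maps of group rings; they send central elements to central elements. The group $L$ acts on $N^\Omega$ by
\[
g(i_\omega(n))=i_{g\omega}\bigl(\kappa(g,\omega)(n)\bigr).
\]
The \emph{induced twisting} is given by the formula familiar from Shapiro's lemma,
\[
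\Delta(g,h)=\prod_{\omega\in\Omega}i_{gh\omega}\Bigl(\delta\bigl(\kappa(g,h\omega),\kappa(h,\omega)\bigr)\Bigr).
\]
It is a normalized $2$-cocycle on $L$ with values in $Z(N^\Omega)$. We set
\begin{equation}\label{defGH}
G=N^\Omega\rtimes L,\qquad H=N^\Omega\rtimes_\Delta L .
\end{equation}

\begin{lemma}\label{inducedtriv}
Let $u,v,z$ be as in definition \ref{deflocal}. Then
\[
U(g)=\prod_\omega i_{g\omega}\bigl(u(\kappa(g,\omega))\bigr),\qquad V(g)=\prod_\omega i_{g\omega}\bigl(v(\kappa(g,\omega))\bigr)
\]
are trivializations of $\Delta$ over $\Z[1/r]$ and $\Z[1/q]$ respectively. Moreover $V(g)=\mathbf z\,U(g)\,g(\mathbf z)^{-1}$, where $\mathbf z=\prod_\omega i_\omega(z)$.
\end{lemma}

\begin{proof}
Fix $\omega$ and write $g'=\kappa(g,h\omega)$ and $h'=\kappa(h,\omega)$. The factors of index $gh\omega$ in $U(g)$, $g(U(h))$ and $U(gh)$ are $u(g')$, $g'(u(h'))$ and $u(g'h')$. They combine to $\delta(g',h')$, as required. The same holds for $V$. The factor of index $g\omega$ in $g(\mathbf z)$ is $\kappa(g,\omega)(z)$, so the last formula follows from \eqref{compatible}.
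\end{proof}

\subsection{From local to integral isomorphisms}
The element $\mathbf z$ is a product of $|\Omega|$ conjugates of a single element. Induction therefore multiplies the $K$-theoretic obstruction by the index of $C$.

\begin{theorem}\label{globalization}
Suppose that $\delta$ is locally trivial, that the order of $\Cl(\Z N)$ divides $[L:C]$, and that $G$ satisfies the Eichler condition. Then $\Z G\cong\Z H$.
\end{theorem}

\begin{proof}
Put $\Lambda=\Z G$ and $\Lambda'=j_U(\Z H)$. By lemma \ref{ju}, $\Lambda'$ is an order in $\Q G$ isomorphic to $\Z H$. Its completions satisfy $\Lambda'_p=\Lambda_p$ for every prime $p\neq r$, since $U$ is defined over $\Z[1/r]$. Since $V$ is defined over $\Z[1/q]\subset\Z_r$, we have $j_V(\Z_rH)=\Lambda_r$. As $j_V$ is $j_U$ followed by conjugation by $\mathbf z$, this gives
\[
\Lambda'_r=\mathbf z^{-1}\Lambda_r\,\mathbf z .
\]
Let $J=J(\mathbf z)$ be the lattice of section \ref{classgroup}. Comparing completions, we see that $\Lambda'$ is its right order:
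\begin{equation}\label{rightorder}
\Lambda'=\{x\in\Q G: Jx\subset J\}.
\end{equation}

We have $\kappa(t_\omega,\omega_0)=1$, so $i_\omega(z)=t_\omega\,i_{\omega_0}(z)\,t_\omega^{-1}$ in $\Q G$. By (K2), $c_G$ is a homomorphism to an abelian group, and hence
\[
c_G(\mathbf z)=|\Omega|\cdot c_G(i_{\omega_0}(z)).
\]
Again by (K2), $c_G(i_{\omega_0}(z))$ comes from $\Cl(\Z N)$, whose order divides $|\Omega|$. Thus $c_G(\mathbf z)=0$. By (K3) the module $J$ is free, so $J=\Lambda x$ for a unit $x$ of $\Q G$. Now \eqref{rightorder} gives $\Lambda'=x^{-1}\Lambda x\cong\Lambda$.
\end{proof}

\section{The counterexample}

We return to the groups $C$ and $N$ and to the twisting $\delta$ of sections 3 and 4. Let $h_N$ be the order of $\Cl(\Z N)$, which is finite by (K1). Let $L=\SL_n(2)$, where $n\geq5$ is so large that $|L|>|S|$ and $L$ contains a copy of $C\times\Z/h_N$. All sufficiently large $n$ qualify, as one sees with permutation matrices. The group $L$ is simple and superperfect \cite{St}, and $h_N$ divides $[L:C]$. Let $G$ and $H$ be the groups \eqref{defGH}.

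The following statement contains theorem \ref{mainintro}.

\begin{theorem}\label{main}
The groups $G$ and $H$ are superperfect and are not isomorphic, and $\Z G\cong\Z H$.
\end{theorem}

\begin{proof}
{\bf I. Homology.} Both groups are extensions of $L$ by $N^\Omega$. The kernel is superperfect by proposition \ref{Nsuperperfect} and the K\"unneth formula, and so is the quotient. The Lyndon--Hochschild--Serre spectral sequence shows that $G$ and $H$ are superperfect.

{\bf II. The group rings.} Suppose that $\Q G$ had a totally definite quaternion component. The image of $G$ in it would be a non-trivial finite perfect subgroup of the multiplicative group of the real quaternions. The only such group is $\SL_2(5)$. But the non-abelian composition factors of $G$ are $\PSL_7(8)$ and $L$, and $A_5$ is not among them. So $G$ satisfies the Eichler condition. Proposition \ref{localtrivial} and theorem \ref{globalization} give $\Z G\cong\Z H$.

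{\bf III. The groups.} Let $\Gamma$ be either $G$ or $H$. We attach an extension to $\Gamma$ in a way that depends only on its isomorphism type.

Since $L$ is not a composition factor of $N^\Omega$, the subgroup $N^\Omega$ is the only normal subgroup of $\Gamma$ with quotient isomorphic to $L$. The subgroup $B^\Omega$ is the largest normal $2$-subgroup of $N^\Omega$, because the quotient is a direct power of $S$. Now $B^\Omega$ is a direct product of copies of $D$. By \eqref{camina}, for $b\in B^\Omega$ the group $[b,B^\Omega]$ is the product of the centres of those factors in which $b$ has a non-central coordinate. The centres of the factors are therefore the minimal non-trivial subgroups of the form $[b,B^\Omega]$. They form a single conjugacy class in $\Gamma$, since $L$ is transitive on $\Omega$ and $M$ is transitive on $E/E_0$.

Let $\Sigma$ be the normalizer in $\Gamma$ of one of these centres. Put $\Sigma_0=\Sigma\cap N^\Omega$, and let $\Sigma_1$ be the smallest normal subgroup of $\Sigma_0$ whose quotient is a $7$-group. By the preceding paragraph, the extension
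\begin{equation}\label{invariant}
1\longrightarrow\Sigma_0/\Sigma_1\longrightarrow\Sigma/\Sigma_1\longrightarrow\Sigma/\Sigma_0\longrightarrow1
\end{equation}
is determined up to isomorphism by the abstract group $\Gamma$.

To compute it, take the factor with indices $\omega_0\in\Omega$ and $E_0\in E/E_0$. Conjugation on $N^\Omega$ is given by the same formula in $G$ and in $H$. In both cases
\[
\Sigma=\{(\mathbf n,g)\in N^\Omega\times L:\ g\in C,\ \mathbf n_{\omega_0}\in B\rtimes A\}.
\]
Hence $\Sigma_0=(B\rtimes A)\times N^{\Omega\setminus\{\omega_0\}}$. Since $B$ is a $2$-group and $N$ is perfect, $\Sigma_1=B\times N^{\Omega\setminus\{\omega_0\}}$. For $g,h\in C$ the $\omega_0$-coordinate of $\Delta(g,h)$ is $\delta(g,h)$. So \eqref{invariant} is $A\rtimes C$ when $\Gamma=G$, and it is $A\rtimes_\delta C$ when $\Gamma=H$. The first extension splits. The second does not, by proposition \ref{nontrivial} and example \ref{examples}(1). Therefore $G\not\cong H$.
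\end{proof}

\section{Larger families and twisted group rings}

\begin{corollary}\label{families}
For every $m\geq1$ there are $m+1$ pairwise non-isomorphic finite superperfect groups with isomorphic integral group rings.
\end{corollary}

\begin{proof}
The groups $G^a\times H^{m-a}$, for $0\leq a\leq m$, are superperfect, and each has integral group ring isomorphic to $(\Z G)^{\otimes m}$. Suppose that two of them are isomorphic. By the Krull--Schmidt theorem we can cancel common factors and get $G^b\cong H^b$ for some $b\geq1$. The same theorem then gives $G\cong H$, which contradicts theorem \ref{main}.
\end{proof}

\begin{remark}
Margolis and Schnabel \cite{MS} compare groups through the whole collection of twisted group rings $R^\beta G$, where $R$ is a commutative ring and $\beta\in H^2(G;R^\times)$. For a superperfect group the universal coefficient theorem gives $H^2(G;R^\times)=0$, so this collection reduces to $RG$. The groups of corollary \ref{families} are thus not separated by twisted group rings over any commutative ring. Each of them is also its own universal central extension, so passing to covering groups does not separate them either.
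\end{remark}

\begin{remark}
Our groups are very large, and the bound on $n$ depends on the class number $h_N$, which we have not computed. The twisting takes its values in an abelian normal subgroup. The method therefore says nothing about groups without non-trivial solvable normal subgroups, and in particular about almost simple groups.
\end{remark}

\end{document}
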